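\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\U}{\mathbf U^+}
\newcommand{\Ua}{{}_{\mathcal A}\mathbf U^+}
\newcommand{\A}{\mathcal A}
\newcommand{\bA}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\E}{\mathbf E}
\newcommand{\bS}{\mathbf S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\bt}{\mathbf t}
\newcommand{\bc}{\mathbf c}
\newcommand{\ot}{\otimes}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}
\title[The canonical basis in arbitrary Kac--Moody type]{An algebraic characterization of the canonical basis\\ in arbitrary Kac--Moody type}
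\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In finite and affine type, the canonical basis is the bar-invariant basis congruent at $q=\infty$ to a PBW basis. We extend this description to every symmetrizable Kac--Moody algebra and every convex order. We construct root vectors, one for each positive root counted with multiplicity, whose ordered monomials form an integral basis and a crystal basis, unitriangular with respect to the canonical basis. Real roots contribute divided powers and isotropic roots contribute Schur functions. Along a root of negative norm the basis turns out to be a free monoid, and the root vectors are its Lyndon words.
\end{abstract}
\maketitle

\section{Introduction.}

Lusztig's first definition of the canonical basis \cite{L1} starts from the ordered monomials in root vectors. They form an integral basis of $\U$ and span a $\Z[q^{-1}]$-lattice $\cL$, and the canonical basis is the bar-invariant basis congruent to them modulo $q^{-1}\cL$. Beck, Chari and Pressley \cite{BCP} identified the lack of suitable imaginary root vectors as the obstacle to such a definition for a general Kac--Moody algebra. They overcame it in symmetric affine type by means of Schur functions. Their theorem was extended to type $A_2^{(2)}$ in \cite{A}, to all affine types, with unitriangularity, by Beck and Nakajima \cite{BN}, and to arbitrary convex orders in affine type in \cite{Mc,MT}. For recent work on these affine bases see \cite{Mu,SZ}.

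Less was known in indefinite type. The braid group gives PBW bases of the subalgebras attached to Weyl group elements \cite{L2,Ki}, but these involve only real roots. Lyndon words in the Chevalley generators give PBW bases over the field $\Q(q)$ \cite{Kh}. The work closest to ours is that of Tingley and Webster \cite{TW}. In every symmetrizable type, they parametrize the simple modules of a Khovanov--Lauda--Rouquier (KLR) algebra by sequences of semicuspidal modules, and they leave the structure of the imaginary semicuspidal modules open beyond affine type.

In this paper we prove the theorem of \cite{BCP} for all symmetrizable Kac--Moody algebras and all convex orders. To each ray $\ell=\R_{\ge0}\beta$ spanned by a root we attach a subalgebra $\U(\ell)$ with a distinguished basis. Ordered products of these bases give an integral basis of $\U$ (Theorem \ref{integral}). The basis of $\U(\ell)$ is governed by the sign of $\beta\cdot\beta$, as one may guess from the identity
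\[
(p^2,p^2)=(1+q^{\beta\cdot\beta})(p,p)^2,
\]
valid for $p\in\U(\ell)$ of indivisible weight $\beta$. If $\beta\cdot\beta>0$, then $p^2$ must be divided by a quantum integer. If $\beta\cdot\beta=0$, it is a sum of two Schur functions. If $\beta\cdot\beta<0$, it is already of norm one at $q=\infty$. We show that in the last case the basis is closed under multiplication and is a free monoid (Theorems \ref{rays} and \ref{signs}). The Lyndon words in its generators are the missing root vectors, and they complete the PBW basis (Theorem \ref{main}). Finally, we give a recursive construction of root vectors which uses neither the canonical basis nor the bar involution, and deduce the algebraic characterization (Theorem \ref{elementary}). As in \cite{BCP,BN}, the existence of the canonical basis is used in the proofs. Along the way we classify the semicuspidal KLR modules of negative norm in terms of cuspidal ones (Corollary \ref{klr}).

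Several ideas are borrowed. The factorization in Section \ref{s:alg} is of Harder--Narasimhan type, as in \cite{Re,TW}. In symmetric type, the dual form of Theorem \ref{integral} is close to what \cite{TW} and \cite{VV} give together. The inner product computation in Section \ref{s:ray} is modelled on Zelevinsky's treatment of self-adjoint Hopf algebras \cite{Z}. Freeness in negative norm is known for the Lie algebra $\bigoplus_{n>0}\mathfrak g_{n\beta}$ \cite[Corollary 11.12]{Kac}, for the canonical basis of a quiver with one vertex and several loops \cite{L3}, and for BPS algebras of totally negative categories \cite{DHS}.

\section{The algebras $\U$ and $\U(\ell)$.}\label{s:alg}

Let $\mathfrak g$ be a symmetrizable Kac--Moody algebra with simple roots $\alpha_i$ ($i\in I$, $I$ finite), root lattice $Q$ and Weyl group $W$. Put $Q^+=\sum_i\N\alpha_i$. We write $\mu\cdot\nu$ for the invariant form, with $\alpha_i\cdot\alpha_i\in2\Z_{>0}$, and $\hgt\nu$ for the height. Put $\A=\Z[q,q^{-1}]$ and $\bA=\Q(q)\cap\Q[[q^{-1}]]$.

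Our conventions are those of \cite{L2}. Thus $\U=\bigoplus_{\nu\in Q^+}\U_\nu$ is the positive part of the quantized enveloping algebra over $\Q(q)$, with generators $E_i$, and $|x|$ is the weight of a homogeneous element $x$. The divided powers $E_i^{(n)}$ generate the $\A$-form $\Ua$. The bar involution fixes the $E_i$ and inverts $q$, and $\sigma$ is the $\Q(q)$-linear anti-automorphism fixing the $E_i$. By \cite[33.1.3]{L2},
\begin{equation}\label{char}
\sum_\nu\dim\U_\nu\,e^\nu=\prod_{\alpha>0}(1-e^\alpha)^{-\mult\alpha}.
\end{equation}

Give $\U\ot\U$ the product $(x_1\ot x_2)(y_1\ot y_2)=q^{|x_2|\cdot|y_1|}x_1y_1\ot x_2y_2$, and let $r:\U\to\U\ot\U$ be the homomorphism with $r(E_i)=E_i\ot1+1\ot E_i$. The components of its iterates are denoted by
\[
r_{\nu_1,\dots,\nu_k}:\U_{\nu_1+\dots+\nu_k}\to\U_{\nu_1}\ot\dots\ot\U_{\nu_k}.
\]
They preserve the $\A$-forms. They are adjoint to the multiplication $m$ for the symmetric form with $(1,1)=1$ and $(E_i,E_j)=\delta_{ij}(1-q^{-\alpha_i\cdot\alpha_i})^{-1}$. This form is $\sigma$-invariant.

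A basis is \emph{almost orthonormal} if its Gram matrix is the identity modulo $q^{-1}\bA$. In a space with such a basis, leading coefficients show that $(x,x)\ne0$ for $x\ne0$, and that the $\bA$-span $\Lambda$ of the basis satisfies
\begin{equation}\label{lattice}
\Lambda=\{x\mid(x,x)\in\bA\}=\{x\mid(x,\Lambda)\subset\bA\}.
\end{equation}
We need the following properties of the canonical basis $\B$; see \cite{Ka} and \cite[14.2.3, 14.4.3]{L2}.

\begin{prop}\label{can}
The set $\B$ is a homogeneous, almost orthonormal, $\sigma$-stable $\A$-basis of $\Ua$ consisting of bar-invariant elements. Every bar-invariant $x\in\Ua$ with $(x,x)\in1+q^{-1}\bA$ belongs to $\pm\B$.\hfill\qedsymbol
\end{prop}

In particular, there is an orthogonal projection onto any subspace of $\U_\nu$. Let $\cL$ be the $\Z[q^{-1}]$-span of $\B$, and let $\B^*=\{b^*\}\subset\U$ be the dual basis.

A \emph{ray} is a set $\ell=\R_{\ge0}\beta$ with $\beta\in Q^+$ indivisible, and its height is $\hgt\beta$. It is a \emph{root ray} if it contains a root. A root ray is \emph{real}, \emph{isotropic} or \emph{negative} according as $\beta\cdot\beta$ is positive, zero or negative.

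\begin{defn}[\cite{TW,MT}]
A total order on a set $\Omega$ of rays is \emph{convex} if the convex cones spanned by any initial segment and by its complement meet only in $0$.
\end{defn}

For example, given a linear form $\theta:Q\to\R$, order all rays lexicographically by the vectors
\begin{equation}\label{lex}
\frac1{\hgt\nu}\bigl(\theta(\nu),(n_i)_{i\in I}\bigr),\qquad \nu=\sum_in_i\alpha_i\in\ell\setminus0.
\end{equation}
This order is convex, since the vector of a sum is a weighted average of the vectors of the summands.

Fix a convex order on $\Omega$. For $\ell\in\Omega$, let $Q_{\ge\ell}$ be the monoid generated by the lattice points on the rays $\ge\ell$ of $\Omega$, and define $Q_{>\ell}$ and $Q_{\le\ell}$ likewise. If $r_{\mu,\mu'}(x)\ne0$, we call $\mu$ a \emph{left weight} and $\mu'$ a \emph{right weight} of $x$. This means that $(x,yz)\ne0$ for some $y,z$ of weights $\mu,\mu'$. A left weight of a product is a sum of left weights of the factors, and similarly on the right.

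\begin{defn}
Let $\U(\ell)$ be the subalgebra spanned by the homogeneous elements of weight in $\ell$ whose left weights lie in $Q_{\ge\ell}$ and whose right weights lie in $Q_{\le\ell}$.
\end{defn}

A \emph{type} of weight $\nu$ is a sequence $\bt=(\nu_1,\dots,\nu_k)$ with sum $\nu$, consisting of nonzero lattice points on rays $\ell_1<\dots<\ell_k$ of $\Omega$. There are finitely many. We write $\bt'>\bt$ if, on the smallest ray where they differ, $\bt'$ has the larger part, a missing part being counted as $0$. Put
\[
\U(\bt)=\U(\ell_1)_{\nu_1}\cdots\U(\ell_k)_{\nu_k}.
\]

\begin{lem}\label{key}
If $x_s\in\U(\ell_s)_{\nu_s}$ for $1\le s\le k$, then
\[
r_\bt(x_1\cdots x_k)=x_1\ot\dots\ot x_k,\qquad r_{\bt'}(x_1\cdots x_k)=0\quad\text{for }\bt'>\bt.
\]
Hence the spaces $\U(\bt)$ are mutually orthogonal, and $m:\bigotimes_s\U(\ell_s)_{\nu_s}\to\U(\bt)$ is an isometry. If $\nu$ lies on $\ell\in\Omega$ and $k\ge2$, then $\ell_1<\ell$; thus $(\nu)$ is the smallest type of weight $\nu$.
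\end{lem}

\begin{proof}
Suppose that $\mu=\mu_1+\dots+\mu_k\ne0$, with $\mu_s\in Q_{\ge\ell_s}$, lies on a ray $\ell'\le\ell_1$ of $\Omega$. Convexity gives $\ell'=\ell_1$. Write $\mu_1=a+\gamma$ with $a\in\ell_1$ and $\gamma\in Q_{>\ell_1}$. Then $\gamma+\mu_2+\dots+\mu_k$ lies in $Q_{>\ell_1}\cap\ell_1=0$, so $\mu_2=\dots=\mu_k=0$. Taking $\mu_s=\nu_s$ proves the last assertion.

Now let $\bt'\ge\bt$ have first part $\nu_1'$, and suppose that $r_{\bt'}(x_1\cdots x_k)\ne0$. The preceding observation applies to $\mu=\nu_1'$ and shows that it is a left weight of $x_1$ lying on $\ell_1$. Since $\bt'\ge\bt$, we get $\nu_1'=\nu_1$. The observation also gives $r_{\nu_1,\nu-\nu_1}(x_1\cdots x_k)=x_1\ot x_2\cdots x_k$. The two formulas follow by induction on $k$, and the statements about the form follow by adjunction.
\end{proof}

From now on $\Omega$ is the set of root rays, with an arbitrary convex order. A linear form $\theta$ is \emph{adapted} to $(\ell,h)$ if it vanishes on $\ell$ and on no other ray, and if, among the root rays of height $\le h$, it is negative on those $<\ell$ and positive on those $>\ell$.

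Such forms exist (cf.\ \cite[\S1.2]{TW}). Indeed, by convexity no nontrivial nonnegative combination of roots above $\ell$ and negatives of roots below $\ell$ lies in $\R\ell$. Gordan's theorem then gives a form vanishing on $\ell$ with the required signs, and we perturb it generically.

For any linear form $\theta$ and any $\nu$ with $\theta(\nu)=0$, put
\[
\mathbf U^\theta_\nu=\{x\in\U_\nu\mid\theta(\mu)\ge0\text{ for every left weight $\mu$ of }x\}.
\]
It is equivalent to require $\theta\le0$ on the right weights.

\begin{prop}\label{factor}
\begin{enumerate}
\item[(i)] $\U_\nu=\bigoplus_\bt\U(\bt)$, the sum being over the types of weight $\nu$.
\item[(ii)] The character of $\U(\ell)$ is $\prod_{\alpha\in\ell}(1-e^\alpha)^{-\mult\alpha}$.
\item[(iii)] If $\theta$ is adapted to $(\ell,h)$ and $\nu\in\ell$ has height $\le h$, then $\U(\ell)_\nu=\mathbf U^\theta_\nu$.
\end{enumerate}
\end{prop}

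\begin{proof}
We first prove (i) and (ii) for an order \eqref{lex} on all rays. Call the products in Lemma \ref{key} ordered, and use induction on $\hgt\nu$. Suppose that $0\ne z\in\U_\nu$ is orthogonal to all ordered products. Let $\ell'$ be the smallest ray containing a nonzero left weight of $z$, and let $\mu$ be the largest left weight on $\ell'$. If $\mu=\nu$, then $z\in\U(\ell')$, which contradicts $(z,z)\ne0$.

Otherwise, by induction, $(z,xy)\ne0$ for ordered products $x=x_1x_2\cdots$ and $y=y_1y_2\cdots$ of weights $\mu$ and $\nu-\mu$. Since $|x_1|$ is a left weight of $z$, Lemma \ref{key} shows that $x=x_1$. Since $\mu+|y_1|$ is a left weight of $z$, its ray is $>\ell'$, and hence so is the ray of $|y_1|$. Thus $xy$ is ordered, again a contradiction. This proves (i). Taking logarithms in \eqref{char} and separating the rays gives (ii). In particular, only root rays contribute to ordered products.

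We now prove (iii) for the given order. The inclusion $\U(\ell)_\nu\subset\mathbf U^\theta_\nu$ is clear. Let $\mu\ne0$ be a left weight of $x\in\mathbf U^\theta_\nu$. Then $(x,y_1\cdots y_kz)\ne0$ for some $z$ and some product $y_1\cdots y_k$ of weight $\mu$ which is ordered for \eqref{lex}. We have $\theta(|y_1|)\ge0$, so $\theta(|y_s|)\ge0$ for all $s$. Each $|y_s|$ lies on a root ray of height $\le h$, and therefore $\mu\in Q_{\ge\ell}$. Right weights are treated in the same way, using the last factor.

By (iii), $\U(\ell)$ agrees up to height $h$ with the algebra defined by \eqref{lex}. As $h$ is arbitrary, (ii) follows. Part (i) now follows from Lemma \ref{key} and \eqref{char} by counting dimensions.
\end{proof}

Let $\pi$ be the orthogonal projection of $\U$ onto $\sum_\ell\U(\ell)$. Its kernel is the sum of the $\U(\bt)$ such that $\bt$ has at least two parts. Within a given weight, write $\U(>\bt)$, $\U(\le\bt)$ and $\U(<\bt)$ for the evident sums. Lemma \ref{key} and adjunction give the following.

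\begin{cor}\label{proj}
Let $\bt=(\nu_1,\dots,\nu_k)$ be a type.
\begin{enumerate}
\item[(i)] The orthogonal projection onto $\U(\bt)$ is $m\circ\pi^{\ot k}\circ r_\bt$.
\item[(ii)] If $y_s\in\U_{\nu_s}$, then $y_1\cdots y_k\in\pi(y_1)\cdots\pi(y_k)+\U(>\bt)$.
\item[(iii)] We have $\U(\le\bt)=\bigcap_{\bt'>\bt}\ker r_{\bt'}$. The map $r_\bt$ sends this space onto $\bigotimes_s\U(\ell_s)_{\nu_s}$, with kernel $\U(<\bt)$.\hfill\qedsymbol
\end{enumerate}
\end{cor}

\section{An integral basis of ordered products.}

Let $\E(\ell)$ be the set of nonzero elements $\pi(b)$ with $b\in\B$ and $|b|\in\ell$. Let $\E$ be the family of products
\[
x=x_1\cdots x_k,\qquad x_s\in\E(\ell_s)\setminus\{1\},\quad\ell_1<\dots<\ell_k,\quad k\ge0,
\]
and put $\bt(x)=(|x_1|,\dots,|x_k|)$. Our aim in this section is the following.

\begin{thm}\label{integral}
The family $\E$ is an $\A$-basis of $\Ua$. There are a bijection $x\mapsto b_x$ from $\E$ to $\B$ and signs $\epsilon_x$ such that
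\begin{equation}\label{tri}
\epsilon_xb_x\in x+\sum_{y\in\E,\ \bt(y)>\bt(x)}q^{-1}\Z[q^{-1}]\,y.
\end{equation}
If $x\in\E(\ell)$, then $\epsilon_x=1$ and $x=\pi(b_x)$.
\end{thm}

\begin{proof}
Fix a weight $\nu\ne0$ and assume the theorem in smaller heights. Then, in those heights, $\E(\ell)$ is an almost orthonormal basis of $\U(\ell)$ contained in $\Ua$. Its elements satisfy $\pi(\bar x)=x$, because $x-b_x$ is a combination of elements of $\B\cap\ker\pi$.

Let $\E'$ consist of the members of $\E$ of weight $\nu$ with at least two factors. By Lemma \ref{key}, it is an almost orthonormal basis of $\U_\nu\cap\ker\pi$, contained in $\Ua$. For $z\in\Ua_\nu$, the element $r_\bt(z)$ is an $\A$-combination of tensors of elements of $\B$. Corollary \ref{proj}(i) therefore gives
\begin{equation}\label{int}
z-\pi(z)\in\sum_{y\in\E'}\A\,y\qquad(z\in\Ua_\nu).
\end{equation}
By Corollary \ref{proj}(ii), $\bar x-x\in\U(>\bt(x))$ for $x\in\E'$. In view of \eqref{int}, the bar involution is unitriangular over $\A$ in the basis $\E'$. By \cite[24.2.1]{L2}, the right-hand side of \eqref{tri} contains a bar-invariant element for each $x\in\E'$. By Proposition \ref{can}, this element has the form $\epsilon_xb_x$ with $b_x\in\B$. These $b_x$ form a basis of $\U_\nu\cap\ker\pi$.

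The projections of the remaining $b\in\B$ of weight $\nu$ are linearly independent, and they are the remaining members of $\E$. For such $b$, write $b-\pi(b)=\sum_{y\in\E'}a_yy$, with $a_y\in\A$ by \eqref{int}. Each $x\in\E'$ is a $\Z[q^{-1}]$-combination of elements of $\B\setminus\{b\}$, so
\[
\sum_ya_y(y,x)=(b,x)\in q^{-1}\bA.
\]
The Gram matrix of $\E'$ is invertible over $\bA$. Hence $a_y\in\A\cap q^{-1}\bA=q^{-1}\Z[q^{-1}]$. This proves \eqref{tri} in all cases, and \eqref{tri} shows that $\E$ is an $\A$-basis.
\end{proof}

Passing to dual bases, we obtain:

\begin{cor}\label{dual}
The elements $b_x^*$ with $\bt(x)\le\bt$ form a basis of $\U(\le\bt)$. Those with $x\in\E(\ell)$ form the basis of $\U(\ell)$ dual to $\E(\ell)$. If $x=x_1\cdots x_k\in\E$ has type $\bt$, then $r_\bt(b_x^*)=\epsilon_x\,b_{x_1}^*\ot\dots\ot b_{x_k}^*$.\hfill\qedsymbol
\end{cor}

\section{The basis along a single ray.}\label{s:ray}

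Here we determine $\E(\ell)$ for a fixed root ray $\ell=\R_{\ge0}\beta$, with $\beta$ indivisible. The statement requires some notation.

Let $T_i$ be the automorphism $T''_{i,1}$ of \cite{L2}. For a positive root $\gamma\notin\ell$, put $e(\gamma)=1$ or $-1$ according as its ray is $>\ell$ or $<\ell$, and put $e(-\gamma)=-e(\gamma)$. This is the sign of $\theta(\gamma)$ when $\theta$ is adapted to $(\ell,h)$ and $h$ is large. Let $w=s_{i_1}\cdots s_{i_k}$ be a reduced expression such that none of the roots $\gamma_a=s_{i_1}\cdots s_{i_{a-1}}\alpha_{i_a}$ lies on $\ell$. We put
\[
T=T_{i_1}^{e(\gamma_1)}\cdots T_{i_k}^{e(\gamma_k)}.
\]

If $\ell$ is real, choose $w$ of minimal length such that $w^{-1}\beta$ is a simple root $\alpha_j$. By minimality, no $\gamma_a$ equals $\beta$.

If $\ell$ is isotropic, then $\beta=w\delta$ for some $w$, where $\delta$ is the null root of an affine subdiagram $J$ \cite[Proposition 5.7]{Kac}. Let $J_0=J\setminus\{0\}$, with the vertex $0$ chosen as in \cite{BN}. An adapted form vanishes on no real root. So, after multiplying $w$ on the right by an element of the finite Weyl group of $J_0$, we may assume that $e(w\alpha_j)=-1$ for all $j\in J_0$.

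For the subalgebra $\U_J$ we use the following result; see \cite[\S3, Theorem 3.13]{BN}, and \cite{BCP} for the symmetric case of the construction. There are explicitly defined commuting elements $\tilde P_{k,j}$ ($k>0$, $j\in J_0$) with weights in $\N\delta$, exactly $\mult(n\delta)$ of which have weight $n\delta$. Put $\tilde P_{0,j}=1$ and $\tilde P_{k,j}=0$ for $k<0$. For a family of partitions $\lambda=(\lambda^{(j)})_{j\in J_0}$, let
\[
S_\lambda=\prod_{j\in J_0}\det\bigl(\tilde P_{\lambda^{(j)}_a-a+b,\,j}\bigr)_{a,b}.
\]

\begin{prop}\label{affine}
The algebra $\U_J$ has a basis of products $E_>S_\lambda E_<$, where $E_>$ (resp.\ $E_<$) is a monomial in root vectors for real roots which are positive (resp.\ negative) modulo $\delta$, relative to $J_0$. Let $Z$ be the span of those products in which $E_>$ and $E_<$ are not both $1$. Then the $S_\lambda$ are orthogonal to $Z$, and they represent the nonzero images of $\B\cap\U_J$ in $\U_J/Z$.\hfill\qedsymbol
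\end{prop}

Finally, if $\ell$ is negative, call $x\in\E(\ell)\setminus\{1\}$ a \emph{prime} if it is not of the form $\pm yz$ with $y,z\in\E(\ell)\setminus\{1\}$.

\begin{thm}\label{rays}
\begin{enumerate}
\item[(i)] If $\ell$ is real, then $\E(\ell)=\{T(E_j^{(n)})\mid n\ge0\}$.
\item[(ii)] If $\ell$ is isotropic, then $\E(\ell)=\{T(S_\lambda)\}$.
\item[(iii)] If $\ell$ is negative, then $\pm\E(\ell)$ is closed under multiplication, and every element of $\E(\ell)$ equals $\pm p_1\cdots p_k$ for a unique sequence of primes.
\end{enumerate}
\end{thm}

We deduce (i) and (ii) from a reflection lemma, and then prove (iii) by computing inner products.

Put $\U[i]=(E_i\U)^\perp$ and ${}^\sigma\U[i]=(\U E_i)^\perp$. By \cite[38.1.2, 38.1.6, 38.2.1]{L2}, these are subalgebras, $T_i$ is an isometry from the first onto the second, and
\[
\U=\bigoplus_nE_i^{(n)}\U[i]=\bigoplus_n{}^\sigma\U[i]E_i^{(n)}.
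\]
By \cite[Theorem 1.2]{L4}, $T_i$ carries the nonzero orthogonal projections of $\B$ to $\U[i]$ onto the nonzero orthogonal projections of $\B$ to ${}^\sigma\U[i]$. Let $\E^\theta_\nu$ be the set of nonzero orthogonal projections of $\B$ to $\mathbf U^\theta_\nu$.

\begin{lem}\label{reflect}
Suppose that $\theta(\nu)=0$ and $\theta(\alpha_i)<0$, and put $\theta'=\theta\circ s_i$. Then $T_i(\mathbf U^\theta_\nu)=\mathbf U^{\theta'}_{s_i\nu}$ and $T_i(\E^\theta_\nu)=\E^{\theta'}_{s_i\nu}$.
\end{lem}

\begin{proof}
We have $\mathbf U^\theta_\nu\subset\U[i]$ and $\mathbf U^{\theta'}_{s_i\nu}\subset{}^\sigma\U[i]$. Let $x\in\mathbf U^\theta_\nu$. We must show that $(T_ix,yz)=0$ whenever $\theta'(|y|)<0$. Write $y=\sum y_nE_i^{(n)}$ with $y_n\in{}^\sigma\U[i]$. Since $\theta'(|y_n|)\le\theta'(|y|)$, we may move $E_i^{(n)}$ into $z$ and assume that $y\in{}^\sigma\U[i]$. Since $T_ix$ is orthogonal to $\U E_i$, we may also assume that $z\in{}^\sigma\U[i]$. Then
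\[
(T_ix,yz)=\bigl(x,T_i^{-1}(y)\,T_i^{-1}(z)\bigr)=0,
\]
because $\theta(|T_i^{-1}y|)=\theta'(|y|)<0$. Exchanging left and right gives the opposite inclusion. For the second statement, note that the projections onto $\mathbf U^\theta_\nu$ and $\mathbf U^{\theta'}_{s_i\nu}$ factor through those onto $\U[i]$ and ${}^\sigma\U[i]$, and that $T_i$ is an isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}(i), (ii)]
Fix $n$, and take $\theta$ adapted to $(\ell,h)$ with $h$ large. By Proposition \ref{factor}(iii) and repeated use of Lemma \ref{reflect}, $T$ carries $\mathbf U^{\theta w}_{nw^{-1}\beta}$ onto $\U(\ell)_{n\beta}$, and $\E^{\theta w}_{nw^{-1}\beta}$ onto the part of $\E(\ell)$ of weight $n\beta$. In the real case $\E^{\theta w}_{n\alpha_j}=\{E_j^{(n)}\}$, which proves (i).

In the isotropic case, a basis element $E_>S_\lambda E_<$ of $Z$ of weight $n\delta$ has $E_>\ne1$, so $\theta w(|E_>|)<0$. It is therefore orthogonal to $\mathbf U^{\theta w}_{n\delta}$. Hence $\mathbf U^{\theta w}_{n\delta}$ lies in the span of the $S_\lambda$ of weight $n\delta$. The two spaces have the same dimension, by Proposition \ref{factor}(ii) and the $W$-invariance of multiplicities. Now (ii) follows from Proposition \ref{affine}.
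\end{proof}

Write $V=\U(\ell)$, $V_n=V\cap\U_{n\beta}$, $\E_n=\E(\ell)\cap V_n$ and $r_{a,b}=r_{a\beta,b\beta}$. Put $r^\ell=\sum_{a,b}r_{a,b}$.

\begin{lem}\label{hopf}
The map $r^\ell$ is an algebra homomorphism $V\to V\ot V$, for the twisted product. If $|x|,|y|\in\ell$, then $\pi(xy)=\pi(x)\pi(y)$.
\end{lem}

\begin{proof}
Take $\theta$ adapted to $(\ell,h)$ with $h$ large, and let $z\in V_{a+b}$. If $\theta(\mu)<0$, then neither $\mu$ nor $a\beta+\mu$ is a left weight of $z$. By coassociativity, $r_{a,b}(z)\in V_a\ot V_b$. If left weights $\mu,\mu'$ of two elements of $V$ have their sum on $\ell$, then $\theta(\mu)=\theta(\mu')=0$, so both lie on $\ell$. Thus $r^\ell$ is multiplicative on $V$. Finally, for $z\in V$,
\[
(xy,z)=(x\ot y,r^\ell z)=(\pi x\ot\pi y,r^\ell z)=(\pi(x)\pi(y),z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}(iii)]
Let $\Lambda_n$ be the $\bA$-span of the almost orthonormal basis $\E_n$. The twisting factors in $V\ot V$ are nonnegative powers of $t=q^{\beta\cdot\beta}\in q^{-1}\bA$. We claim that
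\begin{equation}\label{bounded}
\Lambda_a\Lambda_b\subset\Lambda_{a+b},\qquad r_{a,b}(\Lambda_{a+b})\subset\Lambda_a\ot\Lambda_b.
\end{equation}
By \eqref{lattice} and adjunction, the two inclusions are equivalent. We use induction on $a+b$, and may assume that $a,b>0$. Let $x\in\Lambda_a$ and $y\in\Lambda_b$. Then $r_{a,b}(xy)$ is the component of bidegree $(a,b)$ of $r^\ell(x)r^\ell(y)$. Computing it requires only coproducts and products of total degree $a$ or $b$. By induction it lies in $\Lambda_a\ot\Lambda_b$. Hence $(xy,xy)=(x\ot y,r_{a,b}(xy))\in\bA$, and the claim follows from \eqref{lattice}.

By Lemma \ref{hopf}, the structure constants of $\E(\ell)$ are among those of $\B$, so they are bar-invariant elements of $\A$. By \eqref{bounded} they lie in $\bA$. They are therefore integers.

Let $x\in\E_a$, $y\in\E_b$ and $c\le a$. The term $r_{a_1,a_2}(x)\,r_{b_1,b_2}(y)$ of $r_{c,a+b-c}(xy)$ carries the twisting factor $t^{a_2b_1}$. If $b_1>0$, then $a_1<c\le a$, so $a_2>0$. Modulo $q^{-1}\Lambda_c\ot\Lambda_{a+b-c}$ we thus have
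\begin{equation}\label{cut}
r_{c,a+b-c}(xy)\equiv r_{c,a-c}(x)\,(1\ot y).
\end{equation}
Taking $c=a$ gives
\[
(xy,x'y')\in\delta_{x,x'}\delta_{y,y'}+q^{-1}\bA\qquad(x'\in\E_a,\ y'\in\E_b).
\]
Since $xy$ is an integer combination of $\E_{a+b}$, it follows that $xy\in\pm\E_{a+b}$. It also follows that $\pm xy$ determines $x$ and $y$ once their degrees are given.

Suppose next that $xy=\pm x'y'$ with $x'\in\E_c$, $y'\in\E(\ell)$ and $0<c<a$. Pairing \eqref{cut} with $x'\ot y'$ shows that $r_{c,a-c}(x)\not\equiv0$. So $(x,uv)\notin q^{-1}\bA$ for some $u\in\E_c$ and $v\in\E_{a-c}$. Then $x=\pm uv$, and $x$ is not prime. Consequently, two prime factorizations of the same element have first factors of the same degree. Their first factors therefore agree, and so do the remaining products, up to sign. Uniqueness follows by induction on the degree, and existence is clear.
\end{proof}

\section{Determination of the signs.}

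This section is occupied by the proof of:

\begin{thm}\label{signs}
\begin{enumerate}
\item[(i)] In Theorem \ref{integral}, $\epsilon_x=1$ for all $x$.
\item[(ii)] If $\ell$ is negative, then $\E(\ell)$ is closed under multiplication. It is the free monoid on the primes.
\end{enumerate}
\end{thm}

In \cite{BCP} the signs are fixed by the positivity of $\B$, which is not available in nonsymmetric type. Instead we establish the corresponding statements for the basis of simple KLR modules, which is positive in every type. We then transfer them to $\B^*$, although the two bases differ in general.

Let $e_i^{(n)}$ be the adjoint of right multiplication by $E_i^{(n)}$.

\begin{prop}\label{simple}
There is a homogeneous basis $\bS\ni1$ of $\U$ with the following properties.
\begin{enumerate}
\item[(i)] The structure constants of $m$ and $r$ lie in $\N[q,q^{-1}]$, and those of $r$ are bar-invariant.
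\item[(ii)] If $L\in\bS$ and $r_{\nu_1,\dots,\nu_k}(L)\ne0$, then the coefficient of $L$ in $m(r_{\nu_1,\dots,\nu_k}(L))$ has a nonzero constant term.
\item[(iii)] If $L\in\bS$ and $n$ is maximal with $e_i^{(n)}L\ne0$, then $e_i^{(n)}L\in\bS$. For fixed $i$, the pair $(n,e_i^{(n)}L)$ determines $L$.
\end{enumerate}
The basis $\B^*$ also has property {\rm(iii)}.
\end{prop}

\begin{proof}
This collects results of Khovanov and Lauda \cite{KL1,KL2}, whose $q$ is our $q^{-1}$. They identify $\Ua$, as a twisted bialgebra, with the Grothendieck group of graded projective modules over the KLR algebra. Let $\bS$ be the basis dual to the self-dual indecomposable projectives. It is identified with the set of self-dual simple modules, and $m$ and $r$ become induction and restriction. These functors are exact, and restriction commutes with duality. This gives (i). Part (ii) holds because the adjunction map $\operatorname{Ind}\operatorname{Res}L\to L$ has degree zero and is onto when $\operatorname{Res}L\ne0$. Part (iii) is in \cite[\S3.2]{KL1}, extended to symmetrizable type in \cite{KL2}. For $\B^*$ it is the dual form of \cite[14.3.2, 14.4.2--3]{L2}.
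\end{proof}

Call two bases of a finite-dimensional space \emph{aligned} if they can be ordered so that the transition matrix is unitriangular. Part (iv) below is the usual comparison of bases by string data; cf.\ \cite{BK,Ba}.

\begin{lem}\label{aligned}
\begin{enumerate}
\item[(i)] Direct sums and tensor products of aligned pairs are aligned.
\item[(ii)] If a subspace is spanned by a subset of each of two aligned bases, then the induced bases of the subspace are aligned, and so are those of the quotient.
\item[(iii)] If $X$ and $\{\eta_xx\mid x\in X\}$, with $\eta_x=\pm1$, are aligned with the same basis, then all $\eta_x=1$.
\item[(iv)] In each weight, $\B^*$ and $\bS$ are aligned.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is clear. Two bases are aligned if and only if the expansion of the transition determinant has exactly one nonzero term, and all the entries in this term equal $1$. To see the sufficiency, put that term on the diagonal. The directed graph of the nonzero off-diagonal entries then has no cycle, so the matrix can be made triangular. Parts (ii) and (iii) follow at once from this criterion.

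For (iv), fix a sequence $i_1,i_2,\dots$ containing each element of $I$ infinitely often. Given a homogeneous $x\ne0$, choose $a_1$ maximal with $e_{i_1}^{(a_1)}x\ne0$, then $a_2$ maximal with $e_{i_2}^{(a_2)}e_{i_1}^{(a_1)}x\ne0$, and so on. The process ends at a nonzero scalar $c(x)$. The sequence $\mathbf a(x)=(a_1,a_2,\dots)$ is the lexicographically largest one for which $(x,\cdots E_{i_2}^{(a_2)}E_{i_1}^{(a_1)})\ne0$, and this inner product is $c(x)$.

By Proposition \ref{simple}(iii), on each of $\B^*$ and $\bS$ the map $\mathbf a$ is injective and $c=1$. So every $L\in\bS$ is the sum of an element $b^*$ with $\mathbf a(b^*)=\mathbf a(L)$ and a combination of elements of $\B^*$ with smaller $\mathbf a$.
\end{proof}

\begin{lem}\label{matrix}
Let $F\subset\U_\nu$ be an intersection of kernels of maps $r_{\mu_1,\dots,\mu_l}$, and let $\rho$ be a direct sum of distinct maps $r_{\nu_1,\dots,\nu_k}$. Suppose that $\rho(F)$ has a basis $Y$ of tensors of elements of $\bS$ such that
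\[
m(y)\in F,\qquad\rho(m(y))\in y+\sum_{y'\in Y}q^{-1}\N[q^{-1}]\,y'\qquad(y\in Y).
\]
Then $\rho$ maps $S=\{L\in\bS\cap F\mid\rho(L)\ne0\}$ bijectively onto a basis of $\rho(F)$. If the transition determinant between this basis and $Y$ is a unit of $\A$, then $\rho(S)=Y$.
\end{lem}

\begin{proof}
For $y\in Y$ and $L\in S$, let $N_{yL}$ be the coefficient of $y$ in $\rho(L)$, and $M_{Ly}$ that of $L$ in $m(y)$. Both lie in $\N[q,q^{-1}]$. By positivity, every element of $\bS$ occurring in $m(y)$ lies in $F$. So $NM$ is the matrix of $\rho\circ m$. It is invertible over $\Q(q)$, whence $|S|\ge|Y|$. The constant term of $\operatorname{tr}(NM)$ is $|Y|$, and that of $\operatorname{tr}(MN)$ is at least $|S|$ by Proposition \ref{simple}(ii). Thus $N$ is square and invertible, which is the first assertion.

Suppose that $\det N$ is a unit. Since $N$ is bar-invariant, $\det N=\pm1$. Let $d_L\ge0$ be the highest power of $q$ in column $L$ of $N$, and put $D=\operatorname{diag}(q^{d_L})$. There is no cancellation in $NM$, so both $ND^{-1}$ and $DM$ have entries in $\N[q^{-1}]$. Their values at $q=\infty$ are mutually inverse matrices over $\N$, hence permutation matrices. As $\det(ND^{-1})=\pm q^{-\sum d_L}$, all $d_L$ vanish. By bar-invariance $N$ is constant, so it is a permutation matrix.
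\end{proof}

\begin{proof}[Proof of Theorem \ref{signs}(i)]
We show first, by induction on $\hgt\nu$, that each $\U(\le\bt)\subset\U_\nu$ is spanned by a subset of $\bS$. This includes the spaces $\U(\ell)_\nu$.

Let $\bt$ have $k\ge2$ parts, and take $F=\U(\le\bt)$ and $\rho=r_\bt$. By Corollary \ref{proj}(iii) and induction, $\rho(F)=\bigotimes_s\U(\ell_s)_{\nu_s}$ has a basis $Y$ of tensors of elements of $\bS$. By Lemma \ref{key}, $m(y)\in F$ and $\rho(m(y))=y$ for $y\in Y$. So Lemma \ref{matrix} applies, and $Y$ lies in the $\A$-span of $\rho(S)$. Hence $r_\bt$ maps the elements of $\bS$ in $\U(\le\bt)\setminus\U(<\bt)$ bijectively onto $Y$. The elements of $\bS$ of weight $\nu$ not accounted for by any such $\bt$ lie in $\pi(\U_\nu)$, and by counting they form a basis of it. This completes the induction.

Now apply Lemma \ref{aligned}(ii), (iv) to $\U(\le\bt)/\U(<\bt)$. By Corollary \ref{dual}, $Y$ is aligned with $\{\epsilon_x\,b_{x_1}^*\ot\dots\ot b_{x_k}^*\mid\bt(x)=\bt\}$. The same lemma, applied to the spaces $\U(\ell_s)_{\nu_s}$ and their tensor product, shows that $Y$ is aligned with $\{b_{x_1}^*\ot\dots\ot b_{x_k}^*\}$. By Lemma \ref{aligned}(iii), all $\epsilon_x=1$.
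\end{proof}

\begin{proof}[Proof of Theorem \ref{signs}(ii)]
Keep the notation of Section \ref{s:ray}. The words $u=p_1\cdots p_k$ in the primes form a basis of $V$. Write $u=\eta_u\pi(b_u)$ with $b_u\in\B$ and $\eta_u=\pm1$. The dual basis is $\{\eta_ub_u^*\}$, and $\eta_p=1$ for primes $p$. We must show that all $\eta_u=1$.

Fix $n>0$. Let $\rho_k$ be the direct sum of the maps $r_{a_1\beta,\dots,a_k\beta}$ with $a_s>0$ and $\sum a_s=n$, and put $F_{k,n}=V_n\cap\ker\rho_{k+1}$. By Lemma \ref{hopf} and adjunction, $\rho_k$ acts on the dual basis by cutting words into $k$ nonempty pieces. So $F_{k,n}$ is spanned by the $b_u^*$ with $u$ of degree $n$ and length $\le k$, and
\begin{equation}\label{words}
\rho_k(b_u^*)=\eta_u\,b_{p_1}^*\ot\dots\ot b_{p_k}^*\qquad\text{for }u=p_1\cdots p_k.
\end{equation}
Thus $\rho_k$ identifies $F_{k,n}/F_{k-1,n}$ with $\bigoplus F_{1,a_1}\ot\dots\ot F_{1,a_k}$.

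We show by induction on $n$ that each $F_{k,n}$ is spanned by a subset of $\bS$. Let $k\ge2$. By induction, $\rho_k(F_{k,n})$ has the basis $Y$ of tensors $y=L_1\ot\dots\ot L_k$ with $L_s\in\bS\cap F_{1,a_s}$. Since $r^\ell(L_s)=L_s\ot1+1\ot L_s$, Lemma \ref{hopf} gives $m(y)\in F_{k,n}$ and
\begin{equation}\label{shuffle}
\rho_k(m(y))=\sum_{\tau\in\mathfrak S_k}q^{d(\tau)}L_{\tau(1)}\ot\dots\ot L_{\tau(k)}.
\end{equation}
Here $d(\tau)$ is the sum of $|L_s|\cdot|L_{s'}|$ over the pairs whose order is reversed. It is negative unless $\tau=1$. By Lemma \ref{matrix}, the set $S_k=\bS\cap(F_{k,n}\setminus F_{k-1,n})$ gives a basis of $F_{k,n}/F_{k-1,n}$. We know from the proof of (i) that $\bS\cap V_n$ is a basis of $V_n$. By counting, $\bS\cap F_{1,n}$ is a basis of $F_{1,n}$, and the induction is complete.

By Lemma \ref{aligned} and \eqref{words}, $\rho_k(S_k)$ is aligned with $\{\eta_u\,b_{p_1}^*\ot\dots\ot b_{p_k}^*\}$, while $Y$ is aligned with $\{b_{p_1}^*\ot\dots\ot b_{p_k}^*\}$. The transition determinant between $\rho_k(S_k)$ and $Y$ is therefore $\pm1$. Lemma \ref{matrix} now gives $\rho_k(S_k)=Y$, and Lemma \ref{aligned}(iii) gives $\eta_u=1$.
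\end{proof}

The argument has a consequence for KLR algebras. As in \cite{TW}, up to reversal of the order, a simple module is \emph{semicuspidal} if its class lies in some $V_n$, and \emph{cuspidal} if it lies in $F_{1,n}$.

\begin{cor}\label{klr}
On a negative ray, taking the head of the induced module $L_1\circ\dots\circ L_k$ is a bijection from finite sequences of self-dual simple cuspidal modules to self-dual simple semicuspidal modules.
\end{cor}

\begin{proof}
By adjunction, the restriction of each simple summand of the head contains $y=L_1\ot\dots\ot L_k$ without shift. By \eqref{shuffle}, there is only one such summand. Its class lies in $F_{k,n}$, so it is the element of $S_k$ corresponding to $y$ under the bijection $\rho_k:S_k\to Y$.
\end{proof}

\section{Root vectors and the canonical basis.}

Order the primes on each negative ray totally. A \emph{Lyndon word} is a nonempty word which is lexicographically smaller than each of its proper nonempty suffixes. Every word is uniquely a nonincreasing product of Lyndon words \cite[Theorem 5.1.5]{Lo}. So, if there are $l_n$ Lyndon words of weight $n\beta$, the character of $\U(\ell)$ is $\prod_n(1-e^{n\beta})^{-l_n}$. Proposition \ref{factor}(ii) shows that $l_n=\mult(n\beta)$.

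\begin{defn}
The \emph{root vectors} on a real, isotropic or negative ray are, respectively, the element $T(E_j)$, the elements $T(\tilde P_{k,j})$, and the Lyndon words in the primes. They are indexed by the set $\cR$ of positive roots with multiplicity. For a finitely supported $\bc\in\N^\cR$, let $B_\bc$ be the product over the root rays, in increasing order, of the following factors:
\begin{enumerate}
\item[(i)] on a real ray, the divided power $T(E_j^{(\bc(\beta))})$;
\item[(ii)] on an isotropic ray, $T(S_\lambda)$, where $\lambda^{(j)}$ has $\bc(k,j)$ parts equal to $k$;
\item[(iii)] on a negative ray, the product of the ordinary powers $u^{\bc(u)}$ of the Lyndon words $u$, in decreasing order.
\end{enumerate}
Let $\bt(\bc)$ be the type of this product.
\end{defn}

\begin{thm}\label{main}
Let $\mathfrak g$ be any symmetrizable Kac--Moody algebra, with any convex order. The elements $B_\bc$ form an $\A$-basis of $\Ua$ and a $\Z[q^{-1}]$-basis of $\cL$. There is a bijection $\bc\mapsto b_\bc$ onto $\B$ such that
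\[
b_\bc=B_\bc+\sum_{\bt(\bc')>\bt(\bc)}a_{\bc,\bc'}B_{\bc'},\qquad a_{\bc,\bc'}\in q^{-1}\Z[q^{-1}].
\]
In particular, $\{B_\bc\}$ is a crystal basis. If the Cartan matrix is symmetric, then $a_{\bc,\bc'}\in q^{-1}\N[q^{-1}]$.
\end{thm}

\begin{proof}
By Theorem \ref{rays} and Theorem \ref{signs}(ii), $\bc\mapsto B_\bc$ is a bijection onto $\E$. So all but the last assertion follow from Theorem \ref{integral} and Theorem \ref{signs}(i). By Corollary \ref{proj}(i), the coefficient in $b\in\B$ of an element $x_1\cdots x_k\in\E$ of type $\bt$ is the coefficient of $b_{x_1}\ot\dots\ot b_{x_k}$ in $r_\bt(b)$. In symmetric type this lies in $\N[q,q^{-1}]$ by \cite[14.4.13]{L2}.
\end{proof}

The real and isotropic root vectors are given by formulas, but the primes were defined in terms of $\B$. To characterize $\B$, we replace them by elements built only from $\sigma$, the bilinear form and root vectors of smaller height. The model is the relation $\tilde P_{k,i}=\pi(E_{\delta-\alpha_i}^{(k)}E_{\alpha_i}^{(k)})$ which underlies the sign computation in \cite{BCP}.

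\begin{defn}\label{letters}
We define sets $\Pi_\nu$ of \emph{letters}, for nonzero $\nu$ on negative rays, by induction on $\hgt\nu$. A \emph{monomial} is a product, over the root rays in increasing order, of divided powers $T(E_j^{(n)})$, Schur functions $T(S_\lambda)$, and words in the letters on the given ray. Let $X_\nu$ be the set of monomials of weight $\nu$ all of whose letters have height less than $\hgt\nu$. Put
\[
\Pi_\nu=\{\pi(\sigma(x))\mid x\in X_\nu,\ (\sigma(x),y)\in q^{-1}\bA\text{ for all }y\in X_\nu\}.
\]
\end{defn}

For example, let $\alpha_1\cdot\alpha_1=\alpha_2\cdot\alpha_2=2$ and $\alpha_1\cdot\alpha_2=-a\le-3$, with $\alpha_1<\alpha_2$. For $\nu=\alpha_1+\alpha_2$ we get $X_\nu=\{E_1E_2\}$ and $\Pi_\nu=\{E_2E_1-q^{-a}E_1E_2\}$. The next lemma ensures that the recursion produces enough letters.

\begin{lem}\label{flip}
Let $b\in\B\setminus\{1\}$ have weight on a negative ray $\ell$. Then $\pi(b)=0$ or $\pi(\sigma(b))=0$.
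\end{lem}

\begin{proof}
Otherwise $b^*$ and $\sigma(b^*)=\sigma(b)^*$ both lie in $\U(\ell)$, by Corollary \ref{dual}. Some simple root $\alpha_i$ is a left weight of $b^*$, and hence a right weight of $\sigma(b^*)$. Then $\alpha_i\in Q_{\ge\ell}\cap Q_{\le\ell}$, so $\alpha_i\in\ell$. This is impossible on a negative ray.
\end{proof}

\begin{thm}\label{elementary}
There is a weight-preserving bijection $p\mapsto p'$ from primes to letters with $p'\equiv p$ modulo $q^{-1}\cL$. The monomials of Definition \ref{letters} form an $\A$-basis of $\Ua$, unitriangular with respect to $\B$, and their $\Z[q^{-1}]$-span is $\cL$. For each monomial $x$ there is a unique bar-invariant element in $x+q^{-1}\cL$, and these elements form the canonical basis.
\end{thm}

\begin{proof}
Given a total order on the primes, order each weight of $\E$ as follows. Words are compared first by length and then lexicographically. Schur functions are ordered arbitrarily. General elements are compared first by type and then lexicographically by their factors. We construct the order on the primes and the bijection together, by induction on height, so that
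\begin{equation}\label{prime}
p'\in p+\sum_{y\in\E(\ell),\ y>p}q^{-1}\Z[q^{-1}]\,y\qquad\text{for every prime }p\in\E(\ell).
\end{equation}

For $x\in\E$, let $x'$ be the monomial obtained by replacing each prime $p$ in $x$ by $p'$. Suppose that \eqref{prime} holds for the primes occurring in $x$. Replacing some primes in a word by larger words of the same weights makes the word larger. Hence $x'\in x+\sum_{y>x}q^{-1}\Z[q^{-1}]y$, and Theorem \ref{main} gives
\begin{equation}\label{xprime}
x'\in b_x+\sum_{y>x}q^{-1}\Z[q^{-1}]\,b_y.
\end{equation}

Let $\nu$ lie on a negative ray $\ell$, and assume the construction done in smaller heights. Then $X_\nu$ consists of the $x'$ with $x\in\E$ of weight $\nu$ and not prime. These $x$ are already ordered and satisfy \eqref{xprime}. As $\B$ is almost orthonormal and $\sigma$-stable, the condition on $x'$ in Definition \ref{letters} says exactly that $\sigma(b_x)=b_p$ for a prime $p$. By Lemma \ref{flip}, every prime $p$ of weight $\nu$ arises in this way from a unique non-prime $x=x(p)$. Put $p'=\pi(\sigma(x(p)'))$. Order the primes of weight $\nu$ as the elements $x(p)$ are ordered, placing them after those of smaller height.

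Apply $\pi\circ\sigma$ to \eqref{xprime} with $x=x(p)$. The leading term becomes $p$. For $y>x(p)$, the element $\pi(\sigma(b_y))$ is zero, a word of length at least two, or a prime larger than $p$. This proves \eqref{prime}, which also shows that $p\mapsto p'$ is injective. The induction is complete.

Thus \eqref{xprime} holds for all $x\in\E$. It shows that the monomials form an $\A$-basis of $\Ua$ and a $\Z[q^{-1}]$-basis of $\cL$, and that $b_x\in x'+q^{-1}\cL$. Uniqueness holds because $q^{-1}\cL$ contains no nonzero bar-invariant element.
\end{proof}

\end{document}
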